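\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\one}{\mathbf 1}
\newcommand{\vt}{\vartheta}
\newcommand{\mss}{\mu^N_{\rm ss}}
\newcommand{\bT}{\bar\Theta}

\title[Fourier's law for energy exchange processes]{Hydrostatics and
Fourier's law for boundary driven non-gradient energy exchange processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

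\begin{document}

\begin{abstract}
We prove the hydrodynamic limit, hydrostatics and Fourier's law for a class of
non-gradient energy exchange processes, in any dimension and for arbitrary bath
temperatures. The class contains the processes which Gaspard and Gilbert
obtained from lattices of rarely colliding hard disks and hard spheres. The
proof rests on a weighted relative entropy whose evolution does not involve the
energy current.
\end{abstract}

\maketitle

\section{Introduction}

Boundary driven particle systems are studied in order to derive the transport
laws of nonequilibrium thermodynamics from a microscopic dynamics. For lattice
gases, hydrostatics and Fick's law were obtained in \cite{ELS,KLO}. Farfan,
Landim and Mourragui \cite{FLM} proved them for gradient exclusion processes in
any dimension, using that the stationary profile attracts all solutions of the
hydrodynamic equation. In these models the conserved quantity is bounded at
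each site.

Much less is known for the conduction of heat \cite{BLR}, where it is
unbounded. The available results, such as \cite{KMP,BO}, use duality or closed
equations for correlations. De Masi, Olla and Presutti \cite{DOP} point to the
lack of moment bounds on the current as the obstacle for open systems with
unbounded variables.

The question is central to a two-step program for deriving Fourier's law from
mechanics \cite{GG1,GG2,DL,LO}. Gaspard and Gilbert consider hard disks or
spheres confined to the cells of a lattice. They argue that, when collisions
between neighbours are rare, the energies follow an explicit Markov jump
process. The second step is to derive the heat equation from this process.
It is not of gradient type, and its rates are unbounded at high energy and
vanish at low energy. With this step in view, spectral gap estimates were proved
by Grigo, Khanin and Sz\'asz \cite{GKS} and by Sasada \cite{Sa1}, and the
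variational formula expected for the conductivity was studied in
\cite{Sa2,GG3}. Hydrodynamic limits are known for some gradient models with
power law rates \cite{FIS}. To our knowledge, both the hydrodynamic limit and
Fourier's law have remained open for the Gaspard--Gilbert processes.

We carry out this second step. On the diffusive scale the temperature solves
\[
\alpha\,\partial_t\Theta=\kappa\,\nabla\cdot(\Theta^m\nabla\Theta),
\]
where $\alpha$ is the specific heat and $m=1/2$ for the billiard models. The
stationary state is in local equilibrium at the stationary solution, and its
mean current obeys Fourier's law. The first step, from the billiard to the jump
process, is not addressed here.

The main difficulty is the following. In Yau's method \cite{Y} one compares the
law of the process with a product measure of temperature $\Theta$. The
derivative of the relative entropy contains the energy current tested against
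$\nabla(1/\Theta)$. Estimating this term by the Dirichlet form requires a
moment of order $2+m$ of the energy, whereas the entropy controls only the
first.

We therefore change the functional. If the actual temperature is $T$, the
macroscopic relative entropy is $\alpha\int\{T/\Theta-1-\log(T/\Theta)\}$. We
use instead a microscopic version of
\begin{equation}\label{ballistic}
\alpha\int\Theta\,\{T/\Theta-1-\log(T/\Theta)\}\,du ,
\end{equation}
in which the energy appears only through its total. The weight $\Theta$ is
introduced by integrating in $\theta$ the relative entropy of the marginal on
the set $\{\Theta>\theta\}$. The energy current then cancels exactly. It is
replaced by the flow of entropy across the level sets, which can be bounded
with a moment of order $m$ and then identified.

The functional \eqref{ballistic} is the relative ballistic free energy used for
the Navier--Stokes--Fourier system in \cite{FN,CF}. For power law
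conductivities it is also one of the Lyapunov functionals of \cite{BLMV}.
Entropy balances for marginals are familiar in stochastic thermodynamics
\cite{HE}, and our a priori bound borrows Hopf's extension of boundary data
\cite{Ho}. The non-gradient part of the proof follows the ideas of Varadhan and
Quastel \cite{V,Q,KL}. It needs a version of Varadhan's theorem on closed forms
for unbounded and degenerate rates, which we prove in Section \ref{sec6}.

\section{Notation and Results}\label{sec2}

Let $d\ge1$ and $\Omega=(-1,1)\times\mathbb T^{d-1}$. Its boundary $\Gamma$ has
two faces $\Gamma_\pm=\{u_1=\pm1\}$ and outer normal $\mathbf n$. Put
$\Omega_N=\{-N,\dots,N\}\times(\Z/N\Z)^{d-1}$ and
$\Gamma_N=\{x\in\Omega_N:|x_1|=N\}$. A bond is a pair of nearest neighbours,
and a box is a product of finite intervals. A configuration is a family of
energies $\eta\in(0,\infty)^{\Omega_N}$. We write
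$\cE_\Lambda=\sum_{x\in\Lambda}\eta_x$, and $\tau_x$ for the translations.

Fix $\alpha\ge1$ and $0<m<1$. Given a bond $b=\{x,y\}$, let
$\xi=\eta_x/\cE_b$. For $\xi'\in(0,1)$, let $\eta'$ be obtained from $\eta$ by
replacing $(\eta_x,\eta_y)$ with $(\xi'\cE_b,(1-\xi')\cE_b)$, and write
$G'=G(\eta')$. The generator of the exchanges on $b$ is
\[
L_bG=\cE_b^m\int_0^1k(\xi,\xi')\,(G'-G)\,d\xi' .
\]
Let $B$ be the density of the Beta$(\alpha,\alpha)$ law. We assume that the
Borel function $k$ satisfies:
\begin{enumerate}
\item[({\bf K1})] $B(\xi)k(\xi,\xi')=B(\xi')k(\xi',\xi)$ and
$k(1-\xi,1-\xi')=k(\xi,\xi')$;
\item[({\bf K2})] $k(\xi,\xi')\ge cB(\xi')$ for some $c>0$;
\item[({\bf K3})] $\sup_\xi\int_0^1k(\xi,\xi')^q\,d\xi'<\infty$ for some $q>1$.
\end{enumerate}
For hard spheres \cite{GG2} one has $m=1/2$, $\alpha=3/2$ and, up to a constant,
\[
k(\xi,\xi')=\Big(\frac{\min\{\xi,1-\xi,\xi',1-\xi'\}}{\xi(1-\xi)}\Big)^{1/2}.
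\]
For hard disks \cite{GG1} one has $m=1/2$, $\alpha=1$, and $k$ is given by a
complete elliptic integral. It is bounded below and satisfies ({\bf K3}) for
$q<2$. Both models are thus covered.

Let $\gamma_T$ be the law on $(0,\infty)$ with density proportional to
$v^{\alpha-1}e^{-v/T}$, and let $c_m=\int v^m\gamma_1(dv)$. Write
$\nu_T=\gamma_T^{\otimes\Z^d}$ and $\nu=\nu_1$. For a positive function
$\Theta$ on $\overline\Omega$ let
$\nu^N_\Theta=\bigotimes_{x\in\Omega_N}\gamma_{\Theta(x/N)}$.

The bath temperature is a smooth function $T_\Gamma:\Gamma\to(0,\infty)$. Each
$x\in\Gamma_N$ exchanges energy with an extra site $x^*$, whose energy is drawn
afresh each time:
\[
\mathcal L_NG=\sum_{b\subset\Omega_N}L_bG+
\sum_{x\in\Gamma_N}\int L_{\{x,x^*\}}G\;\gamma_{T_\Gamma(x/N)}(d\eta_{x^*}).
\]
We call $\{x,x^*\}$ a bath bond. Let $\mu^N_t$ be the law at time $t$ of the
process with generator $N^2\mathcal L_N$.

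\subsection{Hydrodynamics}

Let $\cD_b(G)=\frac12\nu[\cE_b^m\int k\,(G'-G)^2d\xi']$. For $p\in\R^d$ and a
bounded local Borel function $g$, consider the formal sums
$R_p=\sum_x(p\cdot x)\eta_x$ and $S_g=\sum_x\tau_xg$. Their increments under an
exchange are well defined. By the symmetries of the lattice there is a number
$\kappa$ such that
\begin{equation}\label{kappa}
\kappa\,|p|^2=\inf_g\sum_{i=1}^d\cD_{\{0,e_i\}}(R_p+S_g).
\end{equation}
Corollary \ref{harmonic} shows that $\kappa>0$. We denote relative entropy by
$H(\cdot|\cdot)$.

\begin{theorem}\label{th1}
Let $\Theta\in C^{1,2}([0,t_0]\times\overline\Omega)$ be a positive solution of
\begin{equation}\label{heat}
\alpha\,\partial_t\Theta=\kappa\,\nabla\cdot(\Theta^m\nabla\Theta),\qquad
\Theta_t=T_\Gamma\ \text{ on }\Gamma .
\end{equation}
If $H(\mu^N_0|\nu^N_{\Theta_0})=o(N^d)$, then
$H(\mu^N_t|\nu^N_{\Theta_t})=o(N^d)$ for every $t\le t_0$.
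\end{theorem}

By the entropy inequality, it follows that
$N^{-d}\sum_x\phi(x/N)\eta_x$ converges in $\mu_t^N$-probability to
$\alpha\int\phi\,\Theta_t\,du$ for every continuous $\phi$.

\subsection{Hydrostatics and Fourier's law}

The process has a unique stationary state $\mss$; see Section \ref{sec8}. Let
$\bT$ be the stationary solution of \eqref{heat}, so that $\bT^{1+m}$ is the
harmonic extension of $T_\Gamma^{1+m}$. Sums involving $\tau_xg$ run over the
sites $x$ for which this function depends only on the energies in $\Omega_N$.

\begin{theorem}\label{th2}
For every $\phi\in C(\overline\Omega)$ and every bounded continuous local
function $g$,
\[
\lim_{N\to\infty}\mss\Big[\,\Big|N^{-d}\sum_x\phi(x/N)\,\tau_xg
-\int_\Omega\phi(u)\,\nu_{\bT(u)}[g]\,du\Big|\,\Big]=0 .
\]
\end{theorem}

The energy current from $x$ to $y$ is $j_{x,y}=L_{\{x,y\}}\eta_y$. For a law
$\mu$ and $\phi\in C^1(\overline\Omega)$, set
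\[
\cJ_N(\mu,\phi)=N^{2-d}\sum_{\{x,y\}\subset\Omega_N}
\mu[j_{x,y}]\,\{\phi(y/N)-\phi(x/N)\},
\]
the sum being over bonds.

\begin{theorem}[Fourier's law]\label{th3}
For every $\phi\in C^1(\overline\Omega)$,
\[
\lim_{N\to\infty}\cJ_N(\mss,\phi)=-\kappa\int_\Omega\bT^m\,\nabla\bT\cdot\nabla\phi\,du .
\]
In particular, for any integers $-N\le n_N<N$,
\[
\lim_{N\to\infty}\frac{2N}{N^{d-1}}\sum_{x:\,x_1=n_N}\mss[j_{x,x+e_1}]
=\frac{\kappa}{1+m}\Big\{\int_{\Gamma_-}T_\Gamma^{1+m}dS-\int_{\Gamma_+}T_\Gamma^{1+m}dS\Big\}.
\]
\end{theorem}

\begin{remark}
The proof of Theorem \ref{th2} also gives the weak convergence of the profile
$\mss[\eta_x^m]$ to $c_m\bT^m$. We do not prove bounds, uniform in $N$, on higher
moments under $\mss$, not even on the mean energy. Theorem \ref{th3} is obtained
without them, although the current grows like $\cE_b^{1+m}$.
\end{remark}

\section{Hydrodynamics, Hydrostatics and Fourier's law}\label{sec3}

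In this section we state three propositions and deduce the theorems from them.
Constants $c$, $C$ do not depend on $N$.

Let $\pi(d\eta)=\prod_x\eta_x^{\alpha-1}d\eta_x$. By ({\bf K1}), the measure
$Q_b(d\eta,d\eta')=\pi(d\eta)\,\cE_b^m\,k\,d\xi'$ is symmetric. Consider a law
$\mu=f\pi$, with expectation $E$. For $A\subset\Omega_N$, let $f_A$ be the
density of its marginal on $A$, and let $\partial A$ be the set of bonds of
$\Omega_N$ with exactly one end in $A$. Define
\begin{align*}
D_b&=\frac12\int(\sqrt{f'}-\sqrt f)^2\,dQ_b ,\\
I_b(A)&=\frac12\int(f_A'-f_A)\log\frac{f_A'}{f_A}\,dQ_b,\qquad b\subset A,\\
\Phi_b(A)&=\frac12\int(f-f')\log\frac{f_A'}{f_A}\,dQ_b,\qquad b\in\partial A .
\end{align*}
In the second line only the energies in $A$ are integrated. Thus $I_b(A)\ge0$ is
the entropy production of the marginal, and $\Phi_b(A)$ is the flow of entropy
out of $A$. Note that $I_b(\Omega_N)\ge4D_b$. For a bath bond, $D_b$ is defined
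with $\mu\otimes\gamma_{T_\Gamma(x/N)}$ in place of $\mu$. Let
$\fD=N^{2-d}\sum_bD_b$, bath bonds included, and let $\fD_\Gamma$ be the
contribution of the bath bonds.

Given a positive weight $w$ on $\overline\Omega$, put
$A_\theta=\{x\in\Omega_N:w(x/N)>\theta\}$. Let $H_A$ be the relative entropy of
the marginals on $A$, and set
\begin{align*}
\cH_w(\mu|\Theta)&=N^{-d}\int_0^\infty H_{A_\theta}(\mu|\nu^N_\Theta)\,d\theta ,\\
\sigma_N(\mu,w)&=N^{2-d}\int_0^\infty\Big\{\sum_{b\in\partial A_\theta}\Phi_b(A_\theta)
-\sum_{b\subset A_\theta}I_b(A_\theta)\Big\}d\theta .
\end{align*}
Since $H_A$ increases with $A$, the functional $\cH_w$ increases with $w$. It is
homogeneous of degree one in $w$, and
\begin{equation}\label{equiv}
(\min w)\,H(\mu|\nu^N_\Theta)\le N^d\,\cH_w(\mu|\Theta)\le(\max w)\,H(\mu|\nu^N_\Theta).
\end{equation}
The first two propositions are proved in Section \ref{sec5}.

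\begin{proposition}\label{p1}
Let $\Theta,w\in C^1([0,t]\times\overline\Omega)$ be positive, with
$\Theta=T_\Gamma$ on $\Gamma$ and $\partial_rw_r\le-\lambda w_r$ for some
$\lambda\ge0$. Put $\cH(r)=\cH_{w_r}(\mu^N_r|\Theta_r)$ and assume
$\cH(0)<\infty$. Then
\begin{align*}
\cH(t)\le\cH(0)+\int_0^t\Big\{&\sigma_N(\mu_r^N,w_r)+\cJ_N(\mu^N_r,w_r/\Theta_r)
-4(\min w_r)\,\fD_\Gamma-\lambda\cH(r)\\
&-\frac{\alpha}{N^d}\sum_x(w_r\,\partial_r\log\Theta_r)(x/N)
\Big(\frac{\mu^N_r[\eta_x]}{\alpha\Theta_r(x/N)}-1\Big)\Big\}\,dr .
\end{align*}
\end{proposition}

The term $\cJ_N$ vanishes when $w_r$ is proportional to $\Theta_r$.

\begin{proposition}\label{p2}
Assume that $H(\mu_0^N|\nu^N_\Theta)=O(N^d)$ for some positive continuous
$\Theta$. Then, for all large $N$ and all $t\ge0$,
\[
N^{-d}\mu_t^N[\cE_{\Omega_N}]+\int_0^t\fD(\mu^N_r)\,dr\le C(1+t).
\]
\end{proposition}

Over long times this bound gives no uniform integrability, so we allow the
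local temperature to be infinite. Let $\cY$ be the algebra of bounded local
Borel functions $Y$ such that, for each $\eta$, the map
$\vt\mapsto Y^\vt(\eta)=Y(\vt\eta)$ extends continuously to $[0,\infty]$. We
call $W$ \emph{admissible} if $W=\cE_\Lambda^mY$ for a box $\Lambda$ and
$Y\in\cY$. For such a function we write $W^\vt=\cE_\Lambda^mY^\vt$, which is the
extension of $\vt^{-m}W(\vt\,\cdot)$ to $[0,\infty]$. Given times $t_N$, let
\[
\langle W\rangle_N=\int_0^1ds\;N^{-d}\sum_x\mu^N_{st_N}\big[W(s,x/N,\tau_x\eta)\big].
\]
The next proposition is proved in Section \ref{sec7}. In it, $\fM$ is the
distribution of the local temperature $\vt$ weighted by $\vt^m$, and $p$ plays
the role of $\nabla\log\vt$.

\begin{proposition}\label{p3}
Assume the hypothesis of Proposition \ref{p2} and $\inf_Nt_N>0$. Every
subsequence has a further subsequence for which there are a finite measure
$\fM(ds,du,d\vt)$ on $[0,1]\times\Omega\times[0,\infty]$ and a field
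$p\in L^2(\fM;\R^d)$ with the following properties.
\begin{enumerate}
\item[(a)] If $\phi\in C([0,1]\times\overline\Omega)$ and $W$ is admissible,
then $\langle\phi W\rangle_N\to\int\phi\,\nu[W^\vt]\,d\fM$.
\item[(b)] Let $\psi=V(s,u)\chi(\eta_0)$, where $V$ and $\nabla V$ are
continuous on $[0,1]\times\overline\Omega$, and either $\chi(v)=v^m$ or
$\chi\in C_c^\infty(0,\infty)$. Then
\[
\int\nu\big[(\partial_{u_i}\psi)^\vt+p_i\,(\eta_0\partial_{\eta_0}\psi)^\vt\big]\,d\fM
=\int_0^1\!\int_\Gamma\mathbf n_i\,\nu_{T_\Gamma}[\psi]\,dS\,ds .
\]
\item[(c)] If $w\in C^1([0,1]\times\overline\Omega)$ is positive, then
\[
\limsup_N\int_0^1\sigma_N(\mu^N_{st_N},w_s)\,ds\le\kappa\int\{p\cdot\nabla w-w|p|^2\}\,d\fM .
\]
\end{enumerate}
\end{proposition}

Let $\Theta\in C^{1,2}([0,1]\times\overline\Omega)$ be positive and equal to
$T_\Gamma$ on $\Gamma$, and let $\zeta\in C^1[0,1]$ be positive. Taking
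$\psi=\zeta\,\partial_{u_i}\Theta\,\eta_0^m$ in (b) and summing over $i$ gives
\[
\int\zeta\,\{\Delta\Theta+m\,p\cdot\nabla\Theta\}\,d\fM
=\iint\zeta\,\nabla\cdot(\Theta^m\nabla\Theta)\,du\,ds .
\]
Moreover,
$p\cdot\nabla\Theta-\Theta|p|^2=-\Theta|p-\nabla\log\Theta|^2-p\cdot\nabla\Theta+|\nabla\Theta|^2/\Theta$.
Hence (c) yields
\begin{equation}\label{key}
\begin{split}
\limsup_N\int_0^1\sigma_N(\mu^N_{st_N},\zeta\Theta)\,ds\le{}&
-\kappa\int\zeta\,\Theta\,|p-\nabla\log\Theta|^2\,d\fM\\
&+\frac\kappa m\int\zeta\,\nabla\cdot(\Theta^m\nabla\Theta)\,\{\Theta^{-m}d\fM-du\,ds\}.
\end{split}
\end{equation}
In the proofs below it suffices to argue along a subsequence given by
Proposition \ref{p3}.

\begin{proof}[Proof of Theorem \ref{th1}]
Fix $0<t\le t_0$ and take $t_N=t$. Apply Proposition \ref{p1} with
$w_r=\zeta_r\Theta_r$, where
$\zeta_r=\exp\{-r(\lambda+\|\partial_r\log\Theta\|_\infty)\}$. By \eqref{key},
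\eqref{heat} and (a) with $W=\eta_0^m$,
\[
\cH(t)\le-\lambda\int_0^t\cH(r)\,dr+\int_0^t\zeta_r\,\mathcal R_N(r)\,dr+o(1),
\]
where, with $\Theta$ evaluated at $(r,x/N)$,
\[
\mathcal R_N(r)=\frac\alpha{N^d}\sum_x\partial_r\Theta\;
\mu^N_r\Big[\frac1m\Big(\frac{\eta_x^m}{c_m\Theta^m}-1\Big)-\Big(\frac{\eta_x}{\alpha\Theta}-1\Big)\Big].
\]

Partition $\Omega_N$ into boxes $\Lambda$ with sides between $\ell$ and $2\ell$,
and let $\rho_\Lambda=(\alpha|\Lambda|)^{-1}\sum_{x\in\Lambda}\eta_x/\Theta$. By
\eqref{L1} below and Proposition \ref{p2}, we may replace $\eta_x^m$ by its
$\nu$-conditional expectation given $\cE_\Lambda$. This equals
$(c_m+o_\ell(1))(\cE_\Lambda/\alpha|\Lambda|)^m$. The mean energy per site is
bounded, so we may also freeze $\Theta$ and $\partial_r\Theta$ in each box. Now
\[
0\le\rho-1-(\rho^m-1)/m\le\rho-1-\log\rho .
\]
Therefore, up to errors whose time integral vanishes as $N\to\infty$ and then
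$\ell\to\infty$,
\[
\mathcal R_N(r)\le CN^{-d}\sum_\Lambda|\Lambda|\,\mu_r^N[\rho_\Lambda-1-\log\rho_\Lambda].
\]

Under $\nu^N_{\Theta_r}$ the variables $\rho_\Lambda$ are independent, with
Gamma laws of mean one and shape $n=\alpha|\Lambda|$. By Stirling's formula the
expectation of $\exp\{\frac n2(\rho_\Lambda-1-\log\rho_\Lambda)\}$ is bounded
uniformly in $n$. The entropy inequality bounds the last display by
$CN^{-d}H(\mu^N_r|\nu^N_{\Theta_r})+C\ell^{-d}$. By \eqref{equiv}, we obtain
\[
\cH(t)\le(C-\lambda)\int_0^t\cH(r)\,dr+o(1)
\]
with $C$ independent of $\lambda$. Choose $\lambda=C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Start the process from $\nu^N_{\bT}$. By Lemma \ref{ergodic} we can choose
$t_N\ge1$ so that $\bar\mu^N=\int_0^1\mu^N_{st_N}ds$ satisfies
\begin{equation}\label{close}
\int\Big(1+\sum_x\eta_x^{1+m}\Big)\,d|\bar\mu^N-\mss|\le N^{-1}.
\end{equation}
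Proposition \ref{p1} with $w=\Theta=\bT$ gives
$\int_0^1\sigma_N(\mu^N_{st_N},\bT)\,ds\ge0$. The last term of \eqref{key}
vanishes for $\bT$, and hence
\begin{equation}\label{slope}
p=\nabla\log\bT\qquad\fM\text{-a.e.}
\end{equation}

Use (b) with $i=1$ and $\psi=V(u)(\eta_0/\bT(u))^m$. By \eqref{slope}, it reads
$\int\partial_{u_1}V\,\bT^{-m}d\fM=\int\partial_{u_1}V\,du$. Every smooth
function on $\overline\Omega$ has the form $\partial_{u_1}V$. So the
$u$-marginal of $\fM$ is $\bT^mdu$.

By linearity and approximation in $C^1$, (b) also holds for
$\psi=V(u)\chi(\eta_0/\bT(u))$ with $V$ smooth and $\chi\in C^\infty_c(0,\infty)$.
By \eqref{slope} the terms containing $\chi'$ cancel, and we get
\[
\int_{\{0<\vt<\infty\}}\partial_{u_1}V\;\gamma_{\vt/\bT(u)}[\chi]\;\vt^{-m}d\fM
=\gamma_1[\chi]\int\partial_{u_1}V\,du .
\]
A mixture of the laws $\gamma_T$ determines the mixing measure, by uniqueness of
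Laplace transforms. Together with the previous paragraph, this shows that the
$(u,\vt)$-marginal of $\fM$ is $\bT(u)^m\,du\,\delta_{\bT(u)}(d\vt)$.

If $g$ is bounded, continuous and local, then $\chi(\eta_0)g$ is admissible.
By (a),
\[
\langle\phi\,\chi(\eta_0)g\rangle_N\to\int\phi\,\nu_{\bT}[\chi(\eta_0)g]\,du .
\]
The case $\phi=g=1$, $\chi\uparrow1$, shows that the cutoff $\chi$ can be
removed. Apply the result to the functions
$\big||\Lambda|^{-1}\sum_{x\in\Lambda}\tau_xg-a\big|$, $a\in\R$, with a fine
partition of unity in $u$. Letting $\Lambda\uparrow\Z^d$, the law of large
numbers under $\nu_T$ gives the assertion for $\bar\mu^N$. It holds for $\mss$
by \eqref{close}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Keep the setting of the previous proof. Apply Proposition \ref{p1} with
$\Theta=\bT$ and $w=\bT(1+\varepsilon\phi)$, where $|\varepsilon|$ is small.
Since $\cH(0)=0$,
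\[
0\le\int_0^1\sigma_N(\mu^N_{st_N},w)\,ds+\varepsilon\,\cJ_N(\bar\mu^N,\phi).
\]
By \eqref{slope}, $p\cdot\nabla w-w|p|^2=\varepsilon\nabla\bT\cdot\nabla\phi$.
Thus (c) gives
\[
\liminf_N\ \varepsilon\Big\{\cJ_N(\bar\mu^N,\phi)+\kappa\int\bT^m\nabla\bT\cdot\nabla\phi\,du\Big\}\ge0 .
\]
Both signs of $\varepsilon$ are allowed, and \eqref{close} permits us to replace
$\bar\mu^N$ by $\mss$. For the second assertion take $\phi(u)=u_1$, and note that
the stationary current is the same across all $2N$ sections.
\end{proof}

\section{Dirichlet forms}\label{sec4}

For a finite set $\Lambda$, let $\Pi_\Lambda$ be the conditional expectation
under $\nu$ given $\cE_\Lambda$ and the energies outside $\Lambda$. It averages
the fractions $(\eta_x/\cE_\Lambda)_{x\in\Lambda}$ with respect to a Dirichlet
law, and commutes with dilations. We use the spectral gap of the Dirichlet--Kac
walk with constant rates (\cite{GF}; see also \cite{Ca,Sa1}). It states that,
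for a constant $C=C(\alpha)$,
\begin{equation}\label{gap}
\Pi_\Lambda|G-\Pi_\Lambda G|^2\le\frac C{|\Lambda|}\sum_{x\ne y\in\Lambda}
\Pi_\Lambda|G-\Pi_{\{x,y\}}G|^2 .
\end{equation}

To handle the factor $\cE_b^m$ we add a packet of energy to the configuration.
Let $\eta$ have law $\nu$, and let $\delta$ be an independent Gamma variable of
shape $m$ and scale one. Write $\mathbb E$ for the joint expectation and
$\one_x$ for the indicator of the site $x$. The law of $\eta+\delta\one_x$ is
exactly $c_m^{-1}\eta_x^m\,\nu$. Define
\[
\cA_{xy}(G)=\mathbb E\,|G(\eta+\delta\one_y)-G(\eta+\delta\one_x)|^2 .
\]
Clearly $\cA_{xy}(G)^{1/2}$ satisfies the triangle inequality in $x,y$.

\begin{lemma}\label{forms}
{\rm(i)} For $x\ne y$, the quantities $\cA_{xy}(G)$ and
$\nu[\cE_{\{x,y\}}^m|G-\Pi_{\{x,y\}}G|^2]$ are comparable. If $\{x,y\}$ is a
bond, they are comparable to $\cD_{\{x,y\}}(G)$.

{\rm(ii)} For $x\ne y$ in a finite set $\Lambda$,
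\[
\nu\Big[\sum_{z\in\Lambda}\eta_z^m\,|G-\Pi_{\{x,y\}}G|^2\Big]
\le C|\Lambda|\max_{z,z'\in\Lambda}\cA_{zz'}(G).
\]

{\rm(iii)} For a box $\Lambda$,
$\nu[\cE_\Lambda^m|G-\Pi_\Lambda G|^2]\le C_\Lambda\sum_{b\subset\Lambda}\cD_b(G)$.
\end{lemma}

\begin{proof}
(i) Both $\cA_{xy}$ and $\cD_{\{x,y\}}$ compare $G$ at two points where
$\Pi_{\{x,y\}}G$ takes the same value. Each point is distributed according to a
measure bounded by $C\cE_{\{x,y\}}^m\nu$. This gives the upper bounds. The lower
bound for $\cD$ is ({\bf K2}).

For the lower bound on $\cA$, note that $\eta_x+\delta+\eta_y$ is distributed as
$\cE_{\{x,y\}}$ under the normalized measure $\cE_{\{x,y\}}^m\nu$. The fractions
$\xi>\xi'$ held by $x$ in the two configurations are independent of this sum.
Their joint density is proportional to
$\xi'^{\,\alpha-1}(\xi-\xi')^{m-1}(1-\xi)^{\alpha-1}$. This is at least
$cB(\xi)B(\xi')$, because $m<1\le\alpha$.

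(ii) The terms $z\in\{x,y\}$ are covered by (i). Let $z$ be another site. For
fixed $\delta$, the function $(\Pi_{\{x,y\}}G)(\eta+\delta\one_x)$ depends on
$\eta_x,\eta_y$ only through their sum. Conditional expectations minimize the
$L^2$ distance, so
\begin{align*}
\nu[\eta_z^m|G-\Pi_{\{x,y\}}G|^2]
&\le c_m\,\mathbb E\,|G(\eta+\delta\one_z)-(\Pi_{\{x,y\}}G)(\eta+\delta\one_x)|^2\\
&\le C\{\cA_{zx}(G)+\cA_{xy}(G)\}.
\end{align*}

(iii) Multiply \eqref{gap} by $\cE_\Lambda^m$ and integrate. Then use
$\cE_\Lambda^m\le\sum_z\eta_z^m$, (ii), the triangle inequality and (i).
\end{proof}

We may multiply $G$ in (iii) by any function of $\cE_\Lambda$ and of the
energies outside $\Lambda$. Hence (iii) also holds with $\pi$ in place of $\nu$.
Apply it to $\sqrt f$, where $\mu=f\pi$, and write
$D_\Lambda=\sum_{b\subset\Lambda}D_b$. Factoring $f-(\Pi_\Lambda\sqrt f)^2$ and
using Schwarz inequality, we get
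\begin{equation}\label{L1}
\int\cE_\Lambda^m\,|f-\Pi_\Lambda f|\,d\pi\le C_\Lambda\big(D_\Lambda\,E[\cE_\Lambda^m]\big)^{1/2}.
\end{equation}
In the same way, for bounded $Y$ with $\Pi_\Lambda Y=0$,
\begin{equation}\label{L2}
\big|E[\cE_\Lambda^mY]\big|\le C_\Lambda\big(D_\Lambda\,E[\cE_\Lambda^mY^2]\big)^{1/2}
+C_\Lambda\|Y\|_\infty D_\Lambda .
\end{equation}

Let $M_x=E[\eta_x^m]$. Since $\Pi_b(\eta_x^m-\eta_y^m)=0$ for $b=\{x,y\}$,
\eqref{L1} gives $|\sqrt{M_x}-\sqrt{M_y}|\le CD_b^{1/2}$. This includes the bath
bonds, for which $\sqrt{M_{x^*}}$ is bounded by a constant $C_1$. Let
$n(x)=N+1-|x_1|$ be the distance from $x$ to the baths. The discrete Hardy
inequality along the lines parallel to $e_1$ gives
\begin{equation}\label{hardy}
N^{2-d}\sum_x\frac{(\sqrt{M_x}-C_1)_+^2}{n(x)^2}\le C\fD .
\end{equation}
In particular, for $0<\varepsilon\le2$,
\begin{equation}\label{strip}
N^{-d}\sum_{x:\,n(x)\le\varepsilon N}M_x\le C\varepsilon+C\varepsilon^2\fD .
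\end{equation}

\section{The weighted entropy}\label{sec5}

This section contains the proofs of Propositions \ref{p1} and \ref{p2}. They
rely on an upper bound for the flow of entropy which holds for every law. Write
$[z]_K=\max\{-K,\min\{z,K\}\}$.

\begin{lemma}\label{flux}
Let $b=\{x,y\}$ with $x\in A$, $y\notin A$, and put $\Delta=\log(f_A'/f_A)$.
Then
\begin{equation}\label{crude}
\Phi_b(A)\le\frac12\int\big((f-f')\Delta\big)_+dQ_b\le C\{D_b(M_x+M_y)\}^{1/2},
\end{equation}
and for $K>0$,
\begin{equation}\label{tail}
\Phi_b(A)\le\frac12\int(f-f')[\Delta]_K\,dQ_b+\frac CK\{D_b(M_x+M_y)\}^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $f_A(v)$ for $f_A$ with $\eta_x$ replaced by $v$. Substitute
$v=\xi'\cE_b$ and use $\cE_b\ge\eta_x\vee v$ to get
\[
E\Big[\cE_b^m\int_0^1\xi'^{\,\alpha}e^\Delta\,d\xi'\Big]
\le\int\pi(d\eta)\,\frac f{f_A}\int_0^\infty(\eta_x\vee v)^{m-1-\alpha}\,v^\alpha f_A(v)\,dv .
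\]
Integration over the energies outside $A$ turns $f/f_A$ into at most one. Since
$m<1$,
\[
\int_0^\infty\eta_x^{\alpha-1}(\eta_x\vee v)^{m-1-\alpha}d\eta_x=Cv^{m-1}.
\]
The right hand side of the previous inequality is therefore at most $CM_x$.

Now $\Delta_+\le\log(1+\xi'^{\,\alpha}e^\Delta)+\alpha\log(1/\xi')$. By
({\bf K3}) and H\"older's inequality,
$\int k\,\Delta_+^4\,d\xi'\le C+C\int\xi'^{\,\alpha}e^\Delta d\xi'$. Hence
\[
\int f\,\Delta_+^4\,dQ_b\le C(M_x+M_y),
\]
and the same bound holds for $\Delta_+^2$.

Both $f-f'$ and $\Delta$ are antisymmetric. The integrals in the statement may
thus be restricted to $\{f>f'\}$, where $f-f'\le2\sqrt f(\sqrt f-\sqrt{f'})$.
Schwarz inequality gives \eqref{crude}. It also gives \eqref{tail}, because
$\Delta-[\Delta]_K\le\Delta_+^2/K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
The initial mean energy is finite. By Lemma \ref{ergodic}, the moments of order
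$1+m$ are integrable in time. In particular, the density of $\mu^N_r$ is an
absolutely continuous curve in $L^1(\pi)$ which solves the forward equation.

Fix $A$, and assume first that $\Theta$ does not depend on time. Let $h$ be the
density of the marginal of $\mu^N_r$ on $A$ with respect to that of
$\nu^N_\Theta$. Let $\varphi_K(z)=\int_1^z[\log v]_K\,dv$, which increases to
$z\log z-z+1$ as $K\uparrow\infty$. Then
\[
\frac d{dr}\,\nu^N_\Theta[\varphi_K(h)]=N^2E\big[\mathcal L_N[\log h]_K\big].
\]
Each bath is reversible for $\nu^N_\Theta$, so its contribution is nonpositive.
If $A=\Omega_N$, it decreases as $K\uparrow\infty$ to a limit which is at most
$-4N^2D_b$.

A bond $b=\{x,y\}\subset\Omega_N$ contributes $N^2$ times
\[
\frac12\int(f-f')\big([\log h']_K-[\log h]_K\big)\,dQ_b .
\]
If $b\subset A$, we first integrate the energies outside $A$, which replaces $f$
by $f_A$. The second factor lies between $0$ and $\log(h'/h)$, and
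$\log(h'/h)-\log(f_A'/f_A)$ is the increment of $\sum_{z\in A}\eta_z/\Theta(z/N)$.
By \eqref{crude} and the moment bound, the positive part of the integrand is
dominated uniformly in $K$. Fatou's lemma then bounds the increment of $H_A$
over any time interval by the integral of the bath terms and of
\[
N^2\Big\{\sum_{b\in\partial A}\Phi_b(A)-\sum_{b\subset A}I_b(A)
+\sum_{\{x,y\}}E[j_{x,y}]\Big(\frac{\one_A(y)}{\Theta(y/N)}-\frac{\one_A(x)}{\Theta(x/N)}\Big)\Big\}.
\]

If $\Theta$ depends on time, then
$H_A(\mu|\nu^N_{\Theta_r})-H_A(\mu|\nu^N_{\Theta_0})$ is an affine function of the
mean energies, with vanishing coefficients on $\Gamma_N$. By Dynkin's formula
the same bound holds with $\Theta_r$, and with the additional term
$-\sum_{x\in A}\partial_r\log\Theta_r\,(E[\eta_x]/\Theta_r-\alpha)$.

Finally, $N^d\cH(r)=\sum_Ac_A(r)H_A(r)$, where $c_A(r)\ge0$ is the length of
$\{\theta:A_\theta=A\}$ for the weight $w_r$, and the sum is over nonempty sets.
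The functions $c_A$ are Lipschitz, and each $H_A$ has bounded variation. Since
$\cH_w$ is increasing and homogeneous in $w$, and
$w_{r+\varepsilon}\le e^{-\lambda\varepsilon}w_r$, we have
$\sum_A\dot c_AH_A\le-\lambda N^d\cH$ almost everywhere. The product rule and
the identity $\sum_Ac_A\one_A(x)=w(x/N)$ complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Let $\rho(u)=1-|u_1|$ and let $\varepsilon>0$ be small. Because
$\int_0d\rho/\rho$ diverges, there is a smooth function $0\le\chi\le1$ of $\rho$
which equals $1$ at $0$, vanishes for $\rho\ge\varepsilon$, and satisfies
$|\chi'|\le\varepsilon/\rho$. Extend $T_\Gamma$ near $\Gamma$ as a function which
is constant in $u_1$, and set $w=1+\chi\,(T_\Gamma-1)$. Then $w=T_\Gamma$ on
$\Gamma$ and $|\nabla w|\le C\varepsilon/\rho$. Moreover, $w$ is bounded above
and below independently of $\varepsilon$.

Apply Proposition \ref{p1} with $\Theta=w$. In $\sigma_N$ we keep only the
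entropy production of the levels $\theta<\min w$, for which
$A_\theta=\Omega_N$. By \eqref{crude} and Schwarz inequality, the integrand in
Proposition \ref{p1} is at most
\[
-c\,\fD+C\,\fD^{1/2}\Big(N^{2-d}\sum_{\{x,y\}}|w(x/N)-w(y/N)|^2(M_x+M_y)\Big)^{1/2}.
\]
For large $N$ we have $|w(x/N)-w(y/N)|\le\min\{C\varepsilon/n(x),C_\varepsilon/N\}$.
By \eqref{hardy}, the expression in parentheses is at most
$C_\varepsilon+C\varepsilon^2\fD$. For $\varepsilon$ small, this gives
\[
\cH_w(\mu_t^N|w)+\frac c2\int_0^t\fD\,dr\le\cH_w(\mu_0^N|w)+Ct .
\]
The relative entropy with respect to any of the measures $\nu^N_\Theta$ controls
the mean energy, by the entropy inequality. Thus $\cH_w(\mu_0^N|w)$ is bounded,
and both estimates follow.
\end{proof}

\section{Potentials}\label{sec6}

The first order correction to local equilibrium is a formal sum, defined up to
functions of the total energy. We describe it as follows. A \emph{potential} is
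a family $F=(F_\Lambda)$ of functions on $(0,\infty)^{\Z^d}$, indexed by boxes,
such that $\nu[\cE_\Lambda^mF_\Lambda^2]<\infty$ and
\[
F_\Lambda=(1-\Pi_\Lambda)F_{\Lambda'}\quad(\Lambda\subset\Lambda'),\qquad
F_{\Lambda+x}=\tau_xF_\Lambda .
\]
The increment of $F_\Lambda$ under an exchange between two sites of $\Lambda$
does not depend on $\Lambda$. We may therefore write $\cD_b(F)$ and
$\cA_{xy}(F)$. By Lemma \ref{forms}, potentials form a Hilbert space with norm
$\|F\|^2=\sum_i\cD_{\{0,e_i\}}(F)$. The formal sums $R_p$ and $S_g$ define
potentials by applying $1-\Pi_\Lambda$.

\begin{theorem}\label{closed}
For every potential $F$ there is $p\in\R^d$ such that $F-R_p$ lies in the
closure of the potentials $S_g$.
\end{theorem}

\begin{proof}
\emph{Step 1: the slope.} Let
$U_\delta(x,y)=F(\eta+\delta\one_y)-F(\eta+\delta\one_x)$. These variables are
square integrable and covariant under translations of $\eta$, and
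$U_\delta(x,y)+U_\delta(y,z)=U_\delta(x,z)$. By the mean ergodic theorem along
each axis,
\[
\mathbb E\,|U_\delta(0,x)-P(\delta)\cdot x|^2=o(|x|^2),\qquad
P_i(\delta)=\mathbb E[U_\delta(0,e_i)\,|\,\delta].
\]
If $\delta'$ is an independent copy of $\delta$, then
\[
U_{\delta+\delta'}(0,x)(\eta)=U_\delta(0,x)(\eta+\delta'\one_x)+U_{\delta'}(0,x)(\eta+\delta\one_0).
\]
The laws of $(\delta+\delta',\eta)$, $(\delta,\eta+\delta'\one_x)$ and
$(\delta',\eta+\delta\one_0)$ have densities with respect to the law of
$(\delta,\eta)$ which are uniformly integrable in $x$. Take $x=ne_i$, divide by
$n$ and pass to the limit in probability. We get
$P(\delta+\delta')=P(\delta)+P(\delta')$ almost everywhere. Being measurable,
$P$ has the form $P(\delta)=\delta p$ almost everywhere. After subtracting
$R_p$, we may assume that
\begin{equation}\label{sublinear}
\cA_{0x}(F)=o(|x|^2).
\end{equation}

\emph{Step 2: a bounded approximation.} Let $\Lambda=\{1,\dots,\ell\}^d$,
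$\Lambda'=\Lambda+\ell e_1$, $\bar\Lambda=\Lambda\cup\Lambda'$ and
$n=|\bar\Lambda|$. By \eqref{sublinear},
$a=1+\max_{x,y\in\bar\Lambda}\cA_{xy}(F)$ is $o(\ell^2)$. Choose $K=K_\ell$ with
\[
an=o(K^2),\qquad K^2=o(\ell^2n),
\]
and put $\Psi=\exp(\mathrm iF_{\bar\Lambda}/K)$. The event
$\{\sum_{z\in\bar\Lambda}\eta_z^m<c_mn/2\}$ has probability at most $e^{-cn}$. By
\eqref{gap} and Lemma \ref{forms}(ii),
\[
\nu\big[|\Psi-\Pi_{\bar\Lambda}\Psi|^2\big]\le Cna/K^2+Cne^{-cn}\to0 .
\]
Thus $Z=\Psi\,\overline{\Pi_{\bar\Lambda}\Psi}$ satisfies $|Z|\le1$ and tends to
$1$ in probability.

Let $G=K\,\mathrm{Im}\,Z$, so that $|G|\le K$. For an exchange between two sites
of $\bar\Lambda$,
\[
G'-G=\mathrm{Im}\big\{Z\,K(e^{\mathrm i(F'-F)/K}-1)\big\}.
\]
Hence $|G'-G|\le|F'-F|$, and $\cA_{xy}(G)\le a$ for $x,y\in\bar\Lambda$. The
squares of the increments $F'-F$ across bonds are translates of $d$ fixed
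integrable functions, so they are uniformly integrable. Since $K\to\infty$ and
$Z\to1$,
\begin{equation}\label{approx}
\max_{b\subset\bar\Lambda}\cD_b(G-F)\to0 .
\end{equation}

\emph{Step 3: localization.} Let $g=\nu[G\,|\,\eta_x,\,x\in\Lambda]$. For
$b\subset\Lambda$, Jensen's inequality gives
\[
\cD_b(g-F)^{1/2}\le\cD_b(G-F)^{1/2}+\cD_b\big(F_b-\nu[F_b\,|\,\eta_x,\,x\in\Lambda]\big)^{1/2}.
\]
The last term is bounded, and it tends to zero with the inverse distance from
$b$ to $\Lambda^c$, by martingale convergence. With \eqref{approx},
\begin{equation}\label{inner}
\sum_{b\subset\Lambda}\cD_b(g-F)^{1/2}=o(\ell^d).
\end{equation}

For the remaining bonds we need a one-dimensional inequality. Let
$\tilde\gamma(dv)=(1+v)^m\gamma_1(dv)$. For bounded $h$,
\begin{equation}\label{chain}
\inf_{z\in\R}\int(h-z)^2d\tilde\gamma\le C\int\tilde\gamma(dv)\int_0^1\{h(v+t)-h(v)\}^2dt .
\end{equation}
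To see this, let $J_j=[j/2,(j+1)/2)$. Let $h_j$ be the Lebesgue average of $h$
on $J_{j+1}$, and $\epsilon_j$ the contribution of $v\in J_j$ to the double
integral. Then $\int_{J_j}(h-h_j)^2d\tilde\gamma\le2\epsilon_j$, and so
$\tilde\gamma(J_j)(h_j-h_{j-1})^2\le C\epsilon_j$ for $j\ge1$. We also have
$\tilde\gamma(J_j)\le Ce^{-(j-i)/4}\tilde\gamma(J_i)$ for $j\ge i\ge1$. Young's
convolution inequality gives
$\sum_j\tilde\gamma(J_j)(h_j-h_0)^2\le C\sum_j\epsilon_j$, which proves
\eqref{chain}.

Let $b=\{x,y\}$ with $x\in\Lambda$, $y\notin\Lambda$. The function $g$ does not
depend on $\eta_y$. By Lemma \ref{forms}(i) and \eqref{chain},
\begin{equation}\label{bdry}
\cD_b(g)\le C\int_0^1\nu\big[(1+\eta_x)^m\{g(\eta+t\one_x)-g(\eta)\}^2\big]\,dt .
\end{equation}
Let $r_t$ be the density of the translate of $\gamma_1$ by $t$ with respect to
$\gamma_1$. It has mean one, and $r_t(v)\le e^t\one\{v>t\}$ because
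$\alpha\ge1$. The difference $g(\eta+t\one_x)-g(\eta)$ is the conditional
expectation, given the energies in $\Lambda$, of
\[
\frac1{|\Lambda'|}\sum_{z\in\Lambda'}\{G(\eta+t\one_x)-G(\eta+t\one_z)\}
+G(\eta)\,\frac1{|\Lambda'|}\sum_{z\in\Lambda'}\{r_t(\eta_z)-1\}.
\]
By independence, the conditional expectation of the second term is at most
$CKn^{-1/2}=o(\ell)$ in absolute value.

For the first term, consider the measure $(1+\eta_x)^m\,\nu(d\eta)\,dt$. Its
images under $\eta+t\one_x$ and $\eta+t\one_z$ have densities with respect to
$\nu$ bounded by $C(1+\eta_x)^m(1\wedge\eta_x)$ and $C(1+\eta_x)^m(1\wedge\eta_z)$.
Both are at most $C\cE_{\{x,z\}}^m$, and $\Pi_{\{x,z\}}G$ takes the same value at
the two points. So the first term contributes at most $Ca$ to \eqref{bdry}, by
Lemma \ref{forms}(i).

We conclude that $\cD_b(g)^{1/2}=o(\ell)$, uniformly over the $O(\ell^{d-1})$
bonds which leave $\Lambda$. The increment of $S_g$ across $\{0,e_i\}$ is a sum
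of translates of the increments of $g$ across the bonds parallel to $e_i$. Of
these bonds, $\ell^d-\ell^{d-1}$ lie in $\Lambda$. By \eqref{inner} and the
triangle inequality, $\|\ell^{-d}S_g-F\|\to0$.
\end{proof}

\begin{corollary}\label{harmonic}
The constant $\kappa$ is positive. If a potential $F$ is orthogonal to all
$S_g$, there is a vector $p$, depending linearly and continuously on $F$, such
that for $b=\{0,e_i\}$ and $|\chi(v)|\le Cv^m$,
\[
\|F\|^2=\kappa|p|^2,\qquad\cD_b(F,\eta_{e_i})=\kappa p_i,\qquad
\nu\big[F_b\{\chi(\eta_{e_i})-\chi(\eta_0)\}\big]=p_i\,\mathrm{Cov}_\nu(\eta_0,\chi(\eta_0)).
\]
\end{corollary}

\begin{proof}
The left hand side of the third identity is a continuous linear functional of
$F$, by Schwarz inequality. It vanishes on $S_g$ by translation invariance, and
takes the stated value on $R_p$. For $\chi(v)=v^m$ the covariance is $mc_m>0$.
Thus $|p|\le C\|R_p+S_g\|$, and $\kappa>0$. By Theorem \ref{closed}, a potential
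orthogonal to all $S_g$ is the projection of some $R_p$ on their orthogonal
complement. The first two identities are then \eqref{kappa} and its
polarization.
\end{pro}
\end{proof}

\section{Local equilibrium and the flow of entropy}\label{sec7}

We now prove Proposition \ref{p3}, passing to subsequences when needed. By
Proposition \ref{p2}, $\int_0^1\fD(\mu^N_{st_N})\,ds\le C$. By \eqref{strip},
$\langle\eta_0^m\rangle_N\le C$, and the sites within distance $\varepsilon N$ of
the baths contribute at most $C\varepsilon$ to this average. If
$W=\cE_\Lambda^mY$ with $Y$ bounded and $\Pi_\Lambda Y=0$, then \eqref{L1} gives
\begin{equation}\label{first}
\int_0^1ds\;N^{1-d}\sum_x\big|\mu^N_{st_N}[\tau_xW]\big|\le C_W .
\end{equation}
The same boundary layer contributes at most $C_W\sqrt\varepsilon$ to
\eqref{first}. Let $\Lambda_\ell=\{-\ell,\dots,\ell\}^d$ and
$T_\ell=\cE_{\Lambda_\ell}/(\alpha|\Lambda_\ell|)$.

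\subsection{Proof of (a)}

Let $\fM_\ell$ be the limit of the measures
$\phi\mapsto\langle T_\ell^m\phi(s,u,T_\ell)\rangle_N$ on the compact set
$[0,1]\times\overline\Omega\times[0,\infty]$. Let $\nu^\ell$ be $\nu$ conditioned
on $T_\ell=1$. If $W$ is admissible and $\ell$ is large, then
$\Pi_{\Lambda_\ell}W$ is the value at $\vt=T_\ell$ of $\vt^m\nu^\ell[W^\vt]$. By
\eqref{first},
\[
\lim_N\langle\phi W\rangle_N=\int\phi\,\nu^\ell[W^\vt]\,d\fM_\ell .
\]
On a fixed box $\Lambda$, the marginal of $\nu^\ell$ converges to that of $\nu$
in total variation, and the mean energy is the same. Hence
$\nu^\ell[W^\vt]\to\nu[W^\vt]$ uniformly in $\vt$. The choice $W=\eta_0^m$ shows
that the measures $\fM_\ell$ have bounded mass. Any limit point $\fM$ satisfies
(a). It gives no mass to $\{u\in\Gamma\}$, by the boundary layer estimate.

\subsection{The first order correction and the proof of (b)}

Let $\cZ$ be the linear span of the products $\phi(s,u)Y(\eta)$ with
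$\phi\in C^1_c([0,1]\times\Omega)$ and $Y\in\cY$. Let $\chi$ be smooth on
$[0,\infty]$ and constant near both ends, and let $g$ be a $C^1$ local function
whose support is compact in its variables. Put
\begin{equation}\label{Yell}
Y_\ell=\chi(T_\ell)\,g(\eta/T_\ell)\in\cY .
\end{equation}
Under $\nu$ we have $Y_\ell^\vt\to\chi(\vt)g(\eta)$ boundedly and almost surely.
Consequently $\{Y^\vt:Y\in\cZ\}$ is dense in $L^2(\fM\otimes\cE_\Lambda^m\nu)$
for every box $\Lambda$.

By \eqref{L2} and (a), for $Y\in\cZ$,
\[
\limsup_NN\big|\langle\cE_\Lambda^m(1-\Pi_\Lambda)Y\rangle_N\big|
\le C_\Lambda\|Y^\vt\|_{L^2(\fM\otimes\cE_\Lambda^m\nu)} .
\]
A diagonal argument and Riesz's theorem provide functions
$F_\Lambda(s,u,\vt;\eta)$ in this space such that
\begin{equation}\label{rep}
\lim_NN\langle\cE_\Lambda^m(1-\Pi_\Lambda)Y\rangle_N=\int\nu[\cE_\Lambda^mF_\Lambda Y^\vt]\,d\fM,
\qquad Y\in\cZ .
\end{equation}
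If $\Lambda\subset\Lambda'$, the function $\cE_\Lambda^m(1-\Pi_\Lambda)Y$ has the
form $\cE_{\Lambda'}^m\tilde Y$, with $\tilde Y\in\cZ$ and
$\Pi_{\Lambda'}\tilde Y=0$. This gives $F_\Lambda=(1-\Pi_\Lambda)F_{\Lambda'}$.
Shifting the summation variable and using \eqref{first} gives
$F_{\Lambda+x}=\tau_xF_\Lambda$. Hence $F(s,u,\vt)$ is a potential for
$\fM$-almost every point, and $\int\|F\|^2d\fM<\infty$.

We claim that $F$ is orthogonal to all $S_g$. Let $\phi Y\in\cZ$, and apply
Dynkin's formula to the bounded function $N^{-d}\sum_x\phi(s,x/N)\tau_xY$. It
gives
\[
N\sum_b\langle\phi\,L_bY\rangle_N=O\big((Nt_N)^{-1}\big).
\]
The sum is finite, $\cE_b^{-m}L_bY\in\cY$, and $\Pi_bL_bY=0$. By \eqref{rep},
\[
\int\phi\sum_b\cD_b(F,Y^\vt)\,d\fM=0 .
\]
Take $Y=Y_\ell$ as in \eqref{Yell}. A bond inside $\Lambda_\ell$ contributes only
if $g$ depends on one of its ends. Each of the $O(\ell^{d-1})$ bonds leaving
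$\Lambda_\ell$ changes $\log T_\ell$ by at most
$\cE_b/\cE_{\Lambda_\ell\setminus b}$. For those bonds
$\cD_b(Y_\ell^\vt)^{1/2}\le C\ell^{-d}$. Letting $\ell\to\infty$, we find
\[
\int\phi\,\chi(\vt)\sum_b\cD_b(F,g)\,d\fM=0 .
\]
The sum is the scalar product of $F$ and $S_g$. A countable family of such $g$
approximates every bounded local function in the relevant norms, and the claim
follows.

Let $p(s,u,\vt)$ be given by Corollary \ref{harmonic}; it belongs to $L^2(\fM)$.
To prove (b), let $W=\chi(\eta_{e_i})-\chi(\eta_0)$, which satisfies
$\Pi_{\{0,e_i\}}W=0$. By \eqref{rep}, the boundary layer estimate for
\eqref{first}, and Corollary \ref{harmonic},
\[
\lim_NN\langle VW\rangle_N=\int Vp_i\,\mathrm{Cov}_\nu\big(\eta_0,\chi(\eta_0)^\vt\big)\,d\fM
=\int p_i\,\nu[(\eta_0\partial_{\eta_0}\psi)^\vt]\,d\fM .
\]
The second equality is integration by parts under $\gamma_1$.

On the other hand, we may sum by parts in $N\langle VW\rangle_N$. By (a), the
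bulk term converges to $-\int\nu[(\partial_{u_i}\psi)^\vt]\,d\fM$. For
$x\in\Gamma_N$, \eqref{L1} on the bath bond $b=\{x,x^*\}$ gives
\[
\big|E[\chi(\eta_x)]-\gamma_{T_\Gamma(x/N)}[\chi]\big|\le C(D_b^{1/2}+D_b).
\]
The average of $D_b$ over time and over the bath bonds is $O(1/N)$. So the
boundary term converges to the right hand side of (b).

\subsection{Proof of (c)}

We begin with the entropy production. Let $G\in\cZ$ and $b=\{0,e_i\}$. Let
$\Lambda\supset b$ be a box such that $G$ depends only on the energies in
$\Lambda$. The inequality
\[
(z'-z)\log(z'/z)\ge2(z'-z)y-\tfrac12(z+z')y^2
\]
holds for $z,z'\ge0$ and $y\in\R$. Take for $y$ the increment of $\tau_xG/N$.
Whenever $x+\Lambda\subset A$, we obtain
\[
N^2I_{x+b}(A)\ge-2N\,E[\tau_xL_bG]-\tfrac12E\Big[\tau_x\Big(\cE_b^m\int k\,(G'-G)^2d\xi'\Big)\Big],
\]
with $G$ evaluated at $(s,x/N)$. The inclusion holds for $A=A_\theta$ if
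$\theta<\min_{z\in x+\Lambda}w(z/N)$, and all the other terms are nonnegative.
By (a), \eqref{first} and \eqref{rep}, the bonds parallel to $e_i$ contribute in
the limit at least
\[
\int w\,\{2\cD_b(F,G^\vt)-\cD_b(G^\vt)\}\,d\fM .
\]
Let $G^\vt$ approach $F_b$, and sum over $i$. By Corollary \ref{harmonic},
\begin{equation}\label{EP}
\liminf_N\int_0^1ds\;N^{2-d}\int_0^\infty\sum_{b\subset A_\theta}I_b(A_\theta)\,d\theta
\ge\kappa\int w|p|^2d\fM .
\end{equation}

Next we compare the flow of entropy with the energy current divided by the local
temperature. Let $e$ be one of the vectors $\pm e_i$, and $b=\{0,e\}$. Put
\[
\Lambda^\pm=\{\pm e,\pm2e,\dots,\pm\ell e\},\qquad
T=\frac{\cE_{\Lambda^-}}{\alpha\ell},\qquad\hat\Delta=\frac{\eta_0-\eta_0'}T ,
\]
and $W_{\ell,K}=\cE_b^m\int k\,[\hat\Delta]_K\,d\xi'$.

\begin{lemma}\label{clausius}
Let $\epsilon_x(s)$ be the maximum of
$(\Phi_{x+b}(A)-E[\tau_xW_{\ell,K}])_+$, computed for $\mu^N_{st_N}$, over the
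sets $A$ which contain $x$ and $x+\Lambda^-$ and do not meet $x+\Lambda^+$. Then
\[
\lim_{K\to\infty}\limsup_{\ell\to\infty}\limsup_{N\to\infty}
\int_0^1ds\;N^{1-d}\sum_x\epsilon_x(s)=0 .
\]
\end{lemma}

\begin{proof}
We write the estimates for $x=0$. By antisymmetry,
$E[W_{\ell,K}]=\frac12\int(f-f')[\hat\Delta]_K\,dQ_b$. Put
$\delta=\eta_0'-\eta_0$. By \eqref{tail}, symmetry and Schwarz inequality,
\[
\Phi_b(A)-E[W_{\ell,K}]\le C(D_bX)^{1/2}+CKD_b+\frac CK\{D_b(M_0+M_e)\}^{1/2},
\]
where
\[
X=\int_{\{\delta>0\}}f\,\big([\Delta]_K-[\hat\Delta]_K\big)^2dQ_b .
\]
The space-time average of $D_b$ is $O(N^{-2})$. It is therefore enough, for
fixed $K$, to bound $X$ uniformly in $A$ by a quantity whose average vanishes as
$N\to\infty$ and then $\ell\to\infty$.

For $L>0$ let
$\mathcal G=\{\cE_b\le LT,\ \cE_b^{m-1}k\le LT^{m-1}\}$. The complement of
$\mathcal G$ contributes at most
$4K^2E[\cE_b^m\int k\,\one_{\mathcal G^c}\,d\xi']$ to $X$. This function is
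admissible and homogeneous of degree $m$. By ({\bf K3}), its $\nu$-expectation
tends to zero as $L\to\infty$, uniformly in $\ell$. In view of (a), it remains
to treat $\mathcal G$ with $L$ fixed.

On $\mathcal G\cap\{\delta>0\}$ we have $-L\le\hat\Delta\le0$. Hence
\[
([\Delta]_K-[\hat\Delta]_K)^2\le C_{K,L}\,|e^\Delta-e^{\hat\Delta}|,\qquad
dQ_b\le LT^{m-1}\pi(d\eta)\,d\delta .
\]
Integrating the energies outside $A$, we bound the contribution of $\mathcal G$
by a constant multiple of
\[
\mathcal N(f)=\int\pi(d\eta_A)\,T^{m-1}\int_0^{LT}
\big|f_A(\eta+\delta\one_0)-e^{-\delta/T}f_A(\eta)\big|\,d\delta .
\]
This is a seminorm in $f$. Since $T$ does not depend on $\eta_0$ and
$\eta_0^{\alpha-1}\le(\eta_0+\delta)^{\alpha-1}$, it satisfies
$\mathcal N(h)\le2L\int T^m|h|\,d\pi$.

Let $\bar f=\Pi_{\{0\}\cup\Lambda^+}f$, and let $\Lambda$ be the box
$\Lambda^-\cup\{0\}\cup\Lambda^+$. Then
\[
\mathcal N(f-\bar f)\le C_{\ell,L}\int\cE_\Lambda^m|f-\Pi_\Lambda f|\,d\pi ,
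\]
whose average is $O(1/N)$ by \eqref{L1}.

The function $\bar f$ depends on the energies in $\{0\}\cup\Lambda^+$ only
through $\eta_0+\cE_{\Lambda^+}$. Under $\pi$, the variable $v=\cE_{\Lambda^+}$
has density proportional to $v^{\alpha\ell-1}$. The substitution
$v\mapsto v-\delta$ thus gives
\[
\bar f_A(\eta+\delta\one_0)=\int\bar f(\eta)\,\Big(1-\frac\delta{\cE_{\Lambda^+}}\Big)_+^{\alpha\ell-1}\pi(d\eta_{A^c}).
\]
It follows that $\mathcal N(\bar f)\le E[\Pi_{\{0\}\cup\Lambda^+}W']$, where
\[
W'=T^{m-1}\int_0^{LT}\Big|\Big(1-\frac\delta{\cE_{\Lambda^+}}\Big)_+^{\alpha\ell-1}-e^{-\delta/T}\Big|\,d\delta .
\]
The function $W'$ is homogeneous of degree $m$ and bounded by $LT^m$. By (a),
the average of the last bound converges to $\nu[W']$ times the mass of $\fM$.
Under $\nu$, both $T$ and $\cE_{\Lambda^+}/(\alpha\ell)$ tend to one. So
$\nu[W']\to0$ as $\ell\to\infty$.
\end{proof}

We have $\Pi_bW_{\ell,K}=0$. As $\ell\to\infty$ and then $K\to\infty$, the
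variable $[\hat\Delta]_K$ converges to $\eta_e'-\eta_e$ in
$L^2(\nu\,\cE_b^mk\,d\xi')$. By \eqref{rep}, \eqref{first} and Corollary
\ref{harmonic}, for $\phi\in C_c([0,1]\times\Omega)$,
\begin{equation}\label{current}
\lim_K\lim_\ell\lim_NN\langle\phi W_{\ell,K}\rangle_N
=-\int\phi\,\cD_b(F,\eta_e)\,d\fM=-\kappa\int\phi\;p\cdot e\;d\fM .
\end{equation}

The set of levels $\theta$ for which $x\in A_\theta$ and $x+e\notin A_\theta$ has
length
\[
N^{-1}\{(-e\cdot\nabla w)_+(x/N)+o(1)\}.
\]
Insert a continuous cutoff with values in $[0,1]$. Let it vanish where
$-e\cdot\nabla w$ or the distance to $\Gamma$ is less than $\varepsilon$, and
equal one where both exceed $2\varepsilon$. By \eqref{crude} and \eqref{strip},
the part removed contributes at most $C\sqrt\varepsilon+o(1)$ to
$\int_0^1\sigma_N\,ds$.

On the support of the cutoff, and for large $N$, the weight decreases along the
segment from $x-\ell e$ to $x+\ell e$. The sets $A_\theta$ in question are
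therefore among those of Lemma \ref{clausius}. Apply that lemma and
\eqref{current}, let $\varepsilon\to0$, and sum over the $2d$ vectors $e$. This
gives
\[
\limsup_N\int_0^1ds\;N^{2-d}\int_0^\infty\sum_{b\in\partial A_\theta}\Phi_b(A_\theta)\,d\theta
\le\kappa\int p\cdot\nabla w\,d\fM .
\]
Together with \eqref{EP}, this proves (c). \qed

\section{Existence and uniqueness of the stationary state}\label{sec8}

In this section $N$ is fixed, and constants may depend on it. Let
$\Xi=1+\sum_x\eta_x^{1+m}$.

\begin{lemma}\label{ergodic}
The process does not explode. It has a unique stationary state $\mss$, and
$\mss[\Xi]<\infty$. If $\mu_0^N$ has finite mean energy, then
$\int_0^t\mu^N_r[\Xi]\,dr<\infty$ for every $t$, and
$\bar\mu_t=t^{-1}\int_0^t\mu_r^Ndr$ satisfies
\[
\lim_{t\to\infty}\int\Xi\,d|\bar\mu_t-\mss|=0 .
\]
\end{lemma}

\begin{proof}
For $b=\{x,y\}$ we have $\eta_x'-\eta_x=-(1-\xi')\eta_x+\xi'\eta_y$. By
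({\bf K2}), ({\bf K3}) and Young's inequality,
\[
L_b\eta_x\le-c\,\eta_x^{1+m}+C\eta_y^{1+m}.
\]
Recall that $n(x)=N+1-|x_1|$, and let
$V=\sum_x(\varepsilon+\varepsilon^2+\dots+\varepsilon^{n(x)})\,\eta_x$. Bonds
orthogonal to $e_1$ do not change $V$. A bond joining $x$ to a site closer to
the baths, or to a bath, contributes $\varepsilon^{n(x)}L_b\eta_x$ to
$\mathcal L_NV$. The coefficient of $\eta_x^{1+m}$ in the resulting upper bound is
at most $-c\varepsilon^{n(x)}+C\varepsilon^{n(x)+1}$. For small $\varepsilon$,
there is thus a constant $C_0$ such that
\begin{equation}\label{drift}
c\,\Xi\le C_0-\mathcal L_NV\le C\,\Xi .
\end{equation}
This excludes explosion and keeps $\mu^N_t[V]$ bounded. It also gives
$\int_0^t\mu_r^N[\Xi]\,dr\le C(1+t)$, so that Dynkin's formula holds for linear
functions.

Next we show that the transition probabilities at time one have a common
minorant on each set $\{V\le R\}$. To reset the energy at a site $x$, perform an
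exchange with the left bath on the line through $x$, with bath energy in
$[1,2]$. Then perform one exchange on each successive bond up to $x$. Suppose
that the donor has energy at least $\epsilon$. As the total energy stays bounded,
({\bf K2}) shows that the new energy of the receiver is sent to
$[\epsilon/4,\epsilon/2]$ with a rate density bounded below. Reset the sites of
each line from right to left, so that a site is never touched after being reset.
The probability that exactly these jumps occur before time one is bounded below.
Hence the law at time one dominates a multiple of Lebesgue measure on a fixed
product of intervals.

By Harris' theorem \cite{HM}, there is a unique stationary state, it has finite
mean energy, and $\bar\mu_t\to\mss$ in total variation. By Fatou's lemma,
$\mss[\Xi]<\infty$. Dynkin's formula gives
$\bar\mu_t[C_0-\mathcal L_NV]\to C_0=\mss[C_0-\mathcal L_NV]$. The last assertion
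now follows from Scheff\'e's lemma and \eqref{drift}.
\end{proof}

\end{document}
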